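\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\CQ{\mathcal{Q}}
\def\CR{\mathcal{R}}
\def\CP{\mathcal{P}}
\def\CT{\mathcal{T}}
\def\fs{\mathfrak{s}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\HH{\mathrm{HH}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the $K$-theory of the full $C^*$-algebra of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the $K$-theory of the {\em full} group $C^*$-algebra of $\GL_n(F)$, where $F$ is a $p$-adic field. We decompose the unitary dual into simplices, and show that the resulting chain complex computes the Hochschild homology of the coordinate ring of the $Q$-system. This yields an explicit spectral sequence for every $n$, and determines the $K$-groups for $n\leq 9$. We also prove, for every $n$, that the map from the $L^{p+}$ completion of $\PGL_n(F)$ to the reduced $C^*$-algebra is an isomorphism on $K$-theory precisely when $(n-1)(1-2/p)<2$.
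\end{abstract}

\maketitle

\section{Introduction}

Fix a non-archimedean local field $F$ of characteristic zero, and let $G$ be a reductive group over $F$. The tempered dual of $G$ is the spectrum of the reduced $C^*$-algebra $C^*_r(G)$, and the $K$-theory of this algebra is well understood. The Baum-Connes conjecture for it was proved by Baum-Higson-Plymen~\cite{BHP} for $\GL_n$ and by Lafforgue~\cite{La} in general. Descriptions in terms of representations have been given by Plymen~\cite{Pl}, Solleveld~\cite{So} and Clare-Crisp~\cite{CC}.

The whole unitary dual is the spectrum of the full $C^*$-algebra $C^*(G)$, and much less is known about its $K$-theory. In semisimple rank one, Julg-Valette~\cite{JV} show that $C^*(G)\to C^*_r(G)$ is an isomorphism on $K$-theory. For simple groups of higher rank this fails because of property (T), and it is a natural problem to determine the kernel. Pierrot~\cite{Pi} has studied the archimedean version of this problem, for groups such as $\mathrm{SL}_3(\CC)$, but we know of no published computation for a $p$-adic group of higher rank.

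A second question is at what point the two $K$-theories begin to differ. Between the two algebras lie the completions $C^*_{L^{p+}}(G)$, for $2\leq p\leq\infty$, defined by the decay of matrix coefficients (see~\cite{SW} and~\cite{dLS}). For $K$-amenable groups, Buss-Echterhoff-Willett~\cite{BEW} prove that all of these have the same $K$-theory. Their method does not apply in the presence of property (T).

For $\GL_n$ one can hope to answer both questions, as Tadi\'c has determined the unitary dual~\cite{T1} and its topology~\cite{T2}. The dual is built from Speh representations $u(\rho,a,b)$ and their complementary series. At one end of a complementary series one finds $u(\rho,a,b)\times u(\rho,a,b)$, and at the other end the series breaks into two pieces. Equating the two ends gives the relations
$$Q_{a,b}^2=Q_{a,b+1}Q_{a,b-1}+Q_{a+1,b}Q_{a-1,b}.$$
These form the $Q$-system of Kirillov-Reshetikhin~\cite{KR}. (The link between ends of complementary series and determinantal identities of this shape was observed by Chenevier-Renard~\cite{CR}.) Let $\CQ$ be the graded ring defined by these relations.

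Our main result, Theorem~\ref{thm:main}, gives a spectral sequence that starts from the dual of the Hochschild homology of $\CQ$ and converges to the $K$-theory of a block of $C^*(\GL_n(F))$. For $n\leq 9$ we show that it degenerates, and we compute the $K$-groups of every block. For the Iwahori block of $\GL_9(F)$, for instance, $K_0$ and $K_1$ are free of rank $160$, while for the reduced algebra they have rank $77$. For $n\geq 10$ the computation is not complete: we identify the $E_2$-page, show that certain differentials are $2$-torsion, and construct independent non-tempered classes, but we do not determine the remaining differentials.

We answer the second question for all $n$. Theorem~\ref{thm:exotic} states that $C^*_{L^{p+}}(\PGL_n(F))\to C^*_r(\PGL_n(F))$ is an isomorphism on $K$-theory if and only if $(n-1)(1-2/p)<2$. For $n\geq 4$ the critical exponent is therefore $2(n-1)/(n-3)$.

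After recalling Tadi\'c's results in section~\ref{sec:tadic}, we state the main theorem in section~\ref{sec:Q}. In section~\ref{sec:families} we construct continuous families of unitary representations that extend to the ends of the complementary series. In section~\ref{sec:cells} we use them to build each block out of matrix algebras over simplices, in the manner of the noncommutative CW complexes of~\cite{ELP}. The main point is that these simplices are the nondegenerate monomials in a simplicial commutative ring. In section~\ref{sec:HH} we recognize this ring as the cyclic bar construction on a resolution of $\CQ$; the circle underlying that construction is the circle of unramified twists. Section~\ref{sec:proof} completes the proof, and section~\ref{sec:exotic} treats the $L^{p+}$ completions.

\section{The Tadi\'c classification} \label{sec:tadic}

Write $G_n=\GL_n(F)$ and $\nu=|\det|$. Normalized parabolic induction is denoted by $\times$; it makes the sum of the Grothendieck groups of the $G_n$ into a commutative ring. We identify a unitary representation of finite length with its space of smooth vectors. Such a representation is semisimple, and so is determined by its class.

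Let $\rho$ be an irreducible unitary supercuspidal representation of some $G_d$, and let $a,b\geq 1$. Let $\delta$ be the square integrable subquotient of $\nu^{(a-1)/2}\rho\times\dots\times\nu^{(1-a)/2}\rho$. The {\em Speh representation} $u(\rho,a,b)$ is the Langlands quotient of $\nu^{(b-1)/2}\delta\times\dots\times\nu^{(1-b)/2}\delta$. When $ab=0$ we take $u(\rho,a,b)$ to be the trivial representation of $G_0$. For real $s$, set
$$c(\rho,a,b;s)=\nu^su(\rho,a,b)\times\nu^{-s}u(\rho,a,b).$$

\begin{thm}[\cite{T1}, \cite{T2}] \label{thm:tadic}
\begin{enumerate}
\item Any product of representations $u(\rho,a,b)$ and $c(\rho,a,b;s)$, with $a,b\geq1$ and $0<s<\frac12$, is irreducible and unitary. Every irreducible unitary representation of $G_n$ is such a product, and it determines the multiset of labels $(\rho,a,b)$ and $(\rho,a,b;s)$ that occur.
\item In the Grothendieck ring,
$$c(\rho,a,b;\tfrac12)=u(\rho,a,b+1)\times u(\rho,a,b-1)+u(\rho,a+1,b)\times u(\rho,a-1,b).$$
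\end{enumerate}
\end{thm}

We refer to the terms in (1) as {\em Speh factors} and {\em complementary factors}. Note that $c(\rho,a,b;s)$ has the class of a unitary representation for every $s$ in the closed interval $[0,\frac12]$.

The Bernstein decomposition~\cite{Be} expresses $C^*(G_n)$ as the $c_0$-direct sum of blocks $A_{\fs}$. A block $\fs$ is given by pairs $(\rho_1,m_1),\dots,(\rho_h,m_h)$, where no two $\rho_i$ are unramified twists of one another. Its representations are those whose supercuspidal support consists of $m_i$ unramified twists of $\rho_i$ for each $i$. When $h=1$ we write $A(\rho,m)$.

Throughout, $U$ denotes a principal congruence subgroup, and $e_U$ the corresponding projection. We take the level so large that every irreducible representation in each of the finitely many blocks under discussion has a nonzero fixed vector. Then $B_{\fs}=e_UA_{\fs}e_U$ is a unital $C^*$-algebra, Morita equivalent to $A_{\fs}$, whose irreducible representations are finite dimensional. We define $B(\rho,m)$ in the same way, and we use the same symbol for a representation in the block and for the corresponding representation of $B_{\fs}$.

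\section{The $Q$-system} \label{sec:Q}

Let $S$ be the polynomial ring over $\ZZ$ in variables $Q_{a,b}$, for $a,b\geq 1$, graded so that $Q_{a,b}$ has {\em weight} $ab$. Put $Q_{a,b}=1$ when $ab=0$, and define
$$f_{a,b}=Q_{a,b}^2-Q_{a,b+1}Q_{a,b-1}-Q_{a+1,b}Q_{a-1,b},\qquad \CQ=S/(f_{a,b}:a,b\geq1).$$
The element $f_{a,b}$ is homogeneous of weight $2ab$.

\begin{lemma} \label{lemma:koszul}
The Koszul complex of the $f_{a,b}$ is a resolution of $\CQ$. The square-free monomials in the $Q_{a,b}$ form a $\ZZ$-basis of $\CQ$.
\end{lemma}
\begin{proof}
Give $Q_{a,b}$ the height $\sqrt{ab}$, and give the Koszul generator attached to $f_{a,b}$ the height $2\sqrt{ab}$. By strict concavity of the square root, the last two terms of $f_{a,b}$ have smaller height than the first. Height therefore defines a filtration of the Koszul complex, finite in each weight, whose associated graded is the Koszul complex of the elements $Q_{a,b}^2$. The homology of the latter lies in degree zero and is free on the square-free monomials.
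\end{proof}

The Hochschild complex of $\CQ$ over $\ZZ$ is graded by weight. Let $\HH_k(\CQ)_m$ be the homology of its weight $m$ part, and let $H^k_m$ be the cohomology of the $\ZZ$-dual of that part. Thus
$$H^k_m\cong\Hom(\HH_k(\CQ)_m,\ZZ)\oplus\mathrm{Ext}^1(\HH_{k-1}(\CQ)_m,\ZZ).$$

\begin{thm} \label{thm:main}
\begin{enumerate}
\item The block $A_{\fs}$ is Morita equivalent to $A(\rho_1,m_1)\otimes\dots\otimes A(\rho_h,m_h)$.
\item For all $\rho$ and $m$ there is a convergent spectral sequence
$$E_2^{k,q}\Rightarrow K_{-k-q}(A(\rho,m)),$$
with $E_2^{k,q}=H^k_m$ for $q$ even and $E_2^{k,q}=0$ for $q$ odd. Its differentials satisfy $2d_r=0$ for $r\equiv 3 \pmod 4$.
\item For $m\leq 9$, the groups $K_0(A(\rho,m))$ and $K_1(A(\rho,m))$ are both free of rank $\kappa_m$, where
$$\begin{array}{c|ccccccccc}
m&1&2&3&4&5&6&7&8&9\\ \hline
\kappa_m&1&2&5&9&17&32&55&96&160
\end{array}$$
\item For all $m$, the kernel of the map from $K_0\oplus K_1$ of $A(\rho,m)$ to that of the reduced $C^*$-algebra has rank at least the number of sets $\Sigma$ of pairs $(a,b)$ of positive integers such that no entry equals $2$, some $b$ exceeds $1$, and $\sum_{\Sigma}ab=m$.
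\end{enumerate}
\end{thm}

By the K\"unneth formula, parts (1) and (3) give:

\begin{cor}
For $n\leq9$, each of the groups $K_0(C^*(G_n))$ and $K_1(C^*(G_n))$ is free abelian, and the block $\fs$ contributes to it a summand of rank $2^{h-1}\kappa_{m_1}\cdots\kappa_{m_h}$.
\end{cor}

For comparison, the ranks for the reduced algebra are $1,2,4,7,12,20,32,50,77$, as one reads off from~\cite{Pl}. They are what one gets on replacing $\CQ$ by the polynomial ring in the $Q_{a,1}$. In weights at most two these rings agree, because $f_{1,1}$ eliminates $Q_{1,2}$; this reflects the theorem of Julg-Valette. In weight three $\CQ$ has one more generator, which we may take to be
$$w=Q_{1,3}-Q_{3,1}-Q_{1,1}(Q_{1,2}-Q_{2,1}).$$
It accounts for property (T) of $\mathrm{SL}_3(F)$. In weight four one finds the relation $Q_{1,1}w=0$, which comes from the complementary series of $G_4$ induced from characters of $G_2\times G_2$.

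\section{Families of unitary representations} \label{sec:families}

We will twice use the following form of the Stone-Weierstrass theorem.

\begin{lemma}[\cite{Di}, 11.1] \label{lemma:rich}
Let $D'$ be a $C^*$-subalgebra of a type I $C^*$-algebra $D$. Suppose that the irreducible representations of $D$ restrict to nonzero irreducible representations of $D'$, and that inequivalent ones remain inequivalent. Then $D'=D$.
\end{lemma}

We also need parabolic induction of Hilbert modules (compare~\cite{Pi}). Let $P$ be a standard parabolic subgroup of $G_n$ with Levi subgroup $M$, and let $E$ be a Hilbert module over a $C^*$-algebra $D$, with a unitary action of $M$. The usual formula defines a Hilbert $D$-module $i_PE$ with a unitary action of $G_n$, the inner product being given by integration over the standard maximal compact subgroup. This construction commutes with specialization at representations of $D$. Since $U$ is normal in the maximal compact subgroup, we have
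\begin{equation} \label{eq:invariants}
(i_PE)^U\cong\bigoplus_{P\backslash G_n/U}E^{U\cap M}.
\end{equation}

\begin{prop} \label{prop:tensor}
The algebra $B_{\fs}$ is isomorphic to a matrix algebra over $\bigotimes_iB(\rho_i,m_i)$.
\end{prop}
\begin{proof}
The algebra $D=\bigotimes_iA(\rho_i,m_i)$ is a block of $C^*(M)$ for a Levi subgroup $M$. Take $E=D$. By \eqref{eq:invariants}, the action of $B_{\fs}$ on $(i_PE)^U$ is a homomorphism from $B_{\fs}$ to a matrix algebra over $\bigotimes_iB(\rho_i,m_i)$. It pulls an irreducible representation $\sigma$ back to $i_P\sigma$. By Theorem~\ref{thm:tadic}, $\sigma\mapsto i_P\sigma$ is a bijection between the two spectra. The homomorphism is therefore injective, and it is surjective by Lemma~\ref{lemma:rich}.
\end{proof}

The invariant form on a complementary series degenerates at $s=\frac12$. Nevertheless we have:

\begin{lemma} \label{lemma:path}
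For each $(\rho,a,b)$ there is a Hilbert $C([0,\frac12])$-module $E$ with a unitary group action, such that $E^U$ is free of finite rank and the fiber of $E$ at $s$ has the class of $c(\rho,a,b;s)$.
\end{lemma}
\begin{proof}
Let $B=B(\rho,2ab)$, and let $N$ be the dimension of $c(\rho,a,b;s)^U$, which does not depend on $s$. The space $X$ of unital $*$-homomorphisms $B\to M_N(\CC)$ is compact for the topology of pointwise convergence. Two of its points are unitarily conjugate exactly when they have the same trace. By compactness, $X/\mathrm{U}(N)$ thus carries the topology of pointwise convergence of traces.

By Theorem~\ref{thm:tadic} the classes of the $c(\rho,a,b;s)$ define a map $[0,\frac12]\to X/\mathrm{U}(N)$. The trace of an element of the Hecke algebra on $c(\rho,a,b;s)$ is continuous in $s$. Such elements are dense in $B$ and the traces have norm at most $N$, so this map is continuous. Paths in the orbit space of an action of a compact Lie group can be lifted (\cite{Br}, Theorem II.6.2). We obtain a homomorphism $B\to C([0,\frac12],M_N(\CC))$, and we take
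$$E=A(\rho,2ab)e_U\otimes_BC([0,\tfrac12],\CC^N).\qedhere$$
\end{proof}

Let $T$ be the circle group of unitary unramified characters of $F^{\times}$. Consider two lists of triples $(\sigma_i,a_i,b_i)_{i\leq l}$ and $(\sigma'_j,a'_j,b'_j)_{j\leq l'}$, with each $\sigma_i$ and $\sigma'_j$ among $\rho_1,\dots,\rho_h$, such that the representations
\begin{equation} \label{eq:family}
\prod_{i}u(\chi_i\sigma_i,a_i,b_i)\times\prod_jc(\chi'_j\sigma'_j,a'_j,b'_j;s_j)
\end{equation}
lie in $\fs$. Here the parameter $(\chi,\chi',s)$ runs over $X=T^{l+l'}\times[0,\frac12]^{l'}$. We twist the Speh representations and the modules of Lemma~\ref{lemma:path} by the characters in $T$, form their external tensor product, and induce. By \eqref{eq:invariants} this gives a homomorphism
$$B_{\fs}\to C(X,M_N(\CC))$$
whose evaluation at each point is the unitary representation with class \eqref{eq:family}. We call these homomorphisms the {\em standard families}. A block has finitely many of them, and each of its irreducible representations is a member of one.

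\begin{lemma} \label{lemma:closure}
Let $(\pi_x)_{x\in X}$ be a standard family and let $Z\subseteq X$. The closure of the set of constituents of the $\pi_x$ with $x\in Z$ is the set of constituents of the $\pi_x$ with $x\in\overline Z$.
\end{lemma}
\begin{proof}
An element of $B_{\fs}$ that vanishes on $Z$ vanishes on $\overline Z$. The closure in question is thus the spectrum of the image of $B_{\fs}$ in $C(\overline Z,M_N(\CC))$. Every irreducible representation of this image is a constituent of an irreducible representation of the ambient algebra, that is, of an evaluation.
\end{proof}

The next lemma is immediate from Theorem~\ref{thm:tadic}.

\begin{lemma} \label{lemma:rigid}
Let $\pi$ be a constituent of a member of a standard family with $l'\geq1$. Then $\pi$ has a complementary factor, or two Speh factors with isomorphic supercuspidal labels, or a Speh factor with $a=2$ or $b=2$.
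\end{lemma}

\section{A cell decomposition of the unitary dual} \label{sec:cells}

Fix $\rho$ and $m$, and let $B=B(\rho,m)$. Choose a continuous surjective homomorphism $z\mapsto\chi_z$ from $\RR$ to $T$ such that $\chi_z\rho\cong\rho$ exactly when $z\in\ZZ$, and write $\rho_z=\chi_z\rho$. We use the coordinates
$$\Delta^k=\{0=t_0\leq t_1\leq\dots\leq t_k\leq t_{k+1}=1\}$$
on the standard simplex, and denote its interior by $\Delta^k_{\circ}$.

Let $\CR_k$ be the polynomial ring over $\ZZ$ in variables $Q_{a,b}(i)$ of weight $ab$ and $C_{a,b}(i,j)$ of weight $2ab$, where $a,b\geq 1$, $0\leq i\leq k$ and $1\leq j\leq k$. We extend this notation by reading $i$ modulo $k+1$, by putting $Q_{a,b}(i)=1$ when $ab=0$, and by setting
\begin{align*}
C_{a,b}(i,0)&=Q_{a,b}(i)^2,\\
C_{a,b}(i,k+1)&=Q_{a,b+1}(i)Q_{a,b-1}(i)+Q_{a+1,b}(i)Q_{a-1,b}(i).
\end{align*}
For $0\leq l\leq k$, let $\partial_l:\CR_k\to\CR_{k-1}$ be the ring homomorphism that lowers by one each argument $i$ or $j$ exceeding $l$. Define degeneracy maps $\CR_k\to\CR_{k+1}$ by raising these arguments instead. This makes $\CR_{\bullet}$ a simplicial ring.

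Call a monomial in $\CR_k$ {\em nondegenerate} if each of $1,\dots,k$ occurs in it as an argument. The other monomials span the degenerate subcomplex. Let $N_{\bullet}$ be the weight $m$ part of the quotient by this subcomplex, with differential $\sum(-1)^l\partial_l$. The nondegenerate monomials of weight $m$ form a basis of $N_{\bullet}$. There are finitely many of them, and they all have $k\leq m$.

Let $\mu\in\CR_k$ be a monomial of weight $m$, and let $t\in\Delta^k$. Substituting
$$Q_{a,b}(i)\mapsto u(\rho_{t_i},a,b),\qquad C_{a,b}(i,j)\mapsto c(\rho_{t_i},a,b;t_j/2)$$
in $\mu$ gives the class of a unitary representation $\pi_{\mu}(t)$. These representations are the evaluations of a homomorphism
$$\pi_{\mu}:B\to C(\Delta^k,M_{\mu}),$$
obtained by pulling back a standard family; here $M_{\mu}$ is a matrix algebra. Let $\epsilon_l:\Delta^{k-1}\to\Delta^k$ be the inclusion of the facet $t_l=t_{l+1}$. Part (2) of Theorem~\ref{thm:tadic} shows that
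\begin{equation} \label{eq:face}
\pi_{\mu}(\epsilon_lt)\cong\bigoplus_{\mu'}\pi_{\mu'}(t)^{\oplus[\partial_l\mu:\mu']},
\end{equation}
where $[\partial_l\mu:\mu']$ is the coefficient of the monomial $\mu'$ in $\partial_l\mu$.

\begin{lemma} \label{lemma:cells}
The map $(\mu,t)\mapsto\pi_{\mu}(t)$ is a bijection from the set of pairs with $\mu\in\CR_k$ nondegenerate of weight $m$ and $t\in\Delta^k_{\circ}$, for varying $k$, onto the spectrum of $B$.
\end{lemma}
\begin{proof}
These representations are irreducible by Theorem~\ref{thm:tadic}. Conversely, an irreducible representation of $B$ is uniquely a product of factors $u(\rho_z,a,b)$ and $c(\rho_z,a,b;s)$ with $0\leq z<1$ and $0<2s<1$. The numbers $t_1<\dots<t_k$ must be the distinct nonzero values of $z$ and $2s$ that occur, and the factors then determine $\mu$.
\end{proof}

We call $\pi_{\mu}(\Delta^k_{\circ})$ a {\em $k$-cell}. The proof shows that if $t$ lies in the $j$-skeleton of $\Delta^k$, then every constituent of $\pi_{\mu}(t)$ lies in a cell of dimension at most $j$. By Lemma~\ref{lemma:closure}, the union of the cells of dimension less than $k$ is closed. Let $I_k$ be the ideal of elements of $B$ that vanish on it, so that
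$$B=I_0\supseteq I_1\supseteq\dots\supseteq I_{m+1}=0.$$

\begin{prop} \label{prop:layers}
The maps $\pi_{\mu}$, for $\mu$ in the basis of $N_k$, induce an isomorphism
$$I_k/I_{k+1}\cong\bigoplus_{\mu}C_0(\Delta^k_{\circ},M_{\mu}).$$
\end{prop}
\begin{proof}
Elements of $\pi_{\mu}(I_k)$ vanish on the boundary of $\Delta^k$, and $\pi_{\mu}(I_{k+1})=0$, so the map is well defined. The spectrum of $I_k/I_{k+1}$ is the union of the $k$-cells. By Lemma~\ref{lemma:cells}, the map induces a bijection of spectra. It is therefore injective, and it is surjective by Lemma~\ref{lemma:rich}.
\end{proof}

The filtration by the $I_k$ gives a spectral sequence~\cite{Sc}
$$E_1^{k,q}=K_{-k-q}(I_k/I_{k+1})\Rightarrow K_{-k-q}(B).$$
Proposition~\ref{prop:layers} identifies $E_1^{k,q}$ with $\Hom(N_k,K_{-q}(\CC))$.

\begin{prop} \label{prop:d1}
The differential $d_1$ is the transpose of the differential of $N_{\bullet}$.
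\end{prop}
\begin{proof}
Let $\mu$ and $\mu'$ be basis elements of $N_k$ and $N_{k-1}$. For each $j$, the map $\pi_{\mu}$ takes $I_j$ to functions that vanish on the $(j-1)$-skeleton. It thus induces a map from our spectral sequence to the Atiyah-Hirzebruch spectral sequence of $\Delta^k$, in which $d_1$ is the simplicial coboundary. It remains to show that the resulting homomorphism from the summand of $\mu'$ to the algebra of the $l$th open facet,
$$\phi:C_0(\Delta^{k-1}_{\circ},M_{\mu'})\to C_0(\Delta^{k-1}_{\circ},M_{\mu}),$$
is multiplication by $[\partial_l\mu:\mu']$ on $K$-theory.

By \eqref{eq:face} and Lemma~\ref{lemma:cells}, the composite of $\phi$ with evaluation at $t$ is the sum of a zero representation and $[\partial_l\mu:\mu']$ copies of evaluation at $t$. So if $e\in M_{\mu'}$ is a projection of rank one and $f$ is a scalar function, then $\phi(fe)=fe'$, where $e'$ is a continuous field of projections of rank $[\partial_l\mu:\mu']$. The corresponding bundle is trivial, since the facet is contractible, and the claim follows.
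\end{proof}

\begin{prop} \label{prop:real}
If $r\equiv3\pmod4$ then $2d_r=0$.
\end{prop}
\begin{proof}
The formula $(\iota f)(g)=\overline{f({}^tg^{-1})}$ defines a conjugate linear $*$-automorphism of the full group $C^*$-algebra, which fixes $e_U$. For $\pi$ irreducible and unitary, $\overline{\pi}$ is the contragredient of $\pi$. The theorem of Gelfand-Kazhdan (\cite{BZ}, Theorem 7.3) thus shows that $g\mapsto\overline{\pi}({}^tg^{-1})$ is isomorphic to $\pi$. Hence $\iota$ preserves every primitive ideal, and in particular it preserves $B$ and each $I_k$.

For $j\geq1$ the group $K_j$ is a homotopy group of the stable general linear group, so $\iota$ acts on it, compatibly with boundary maps. On $C_0(\Delta^k_{\circ},M_{\mu})$ the map $\iota$ acts pointwise. With $f$ and $e$ as in the previous proof, it takes $fe$ to $\overline fe'$ for a field $e'$ of projections of rank one. So, for $q$ sufficiently negative, $\iota$ acts on $E_1^{k,q}$ as complex conjugation acts on $K_{-q}(\CC)$, namely by $(-1)^{q/2}$. The differential $d_r$ commutes with $\iota$ and lowers $q$ by $r-1$. When $r\equiv 3\pmod 4$ this forces $d_r=-d_r$. By Bott periodicity the same holds for all $q$.
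\end{proof}

\section{Hochschild homology} \label{sec:HH}

We now identify the complex $N_{\bullet}$. For the standard facts on Hochschild complexes used here, see~\cite{Lo}.

\begin{prop} \label{prop:HH}
The complex $N_{\bullet}$ is homotopy equivalent to the weight $m$ part of the Hochschild complex of $\CQ$.
\end{prop}
\begin{proof}
Let $S'$ be the polynomial ring in variables $C_{a,b}$ of weight $2ab$. Make $S$ into an $S'$-bimodule by letting $C_{a,b}$ act on the right by $Q_{a,b}^2$ and on the left by $Q_{a,b}^2-f_{a,b}$. The Hochschild complex $\CP_j=S\otimes(S')^{\otimes j}$ of this bimodule is a simplicial commutative ring. Since $S'$ is a polynomial ring, the homology of $\CP_{\bullet}$ is the Koszul homology of the differences of the two actions, that is, of the $f_{a,b}$. By Lemma~\ref{lemma:koszul}, the augmentation $\CP_{\bullet}\to\CQ$ is a quasi-isomorphism of complexes of free abelian groups.

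Apply the cyclic bar construction in each degree, to obtain the bisimplicial ring $(k,j)\mapsto\CP_j^{\otimes(k+1)}$. For fixed $k$, the K\"unneth formula shows that its map to $\CQ^{\otimes(k+1)}$ is a quasi-isomorphism. By the Eilenberg-Zilber theorem, the diagonal $k\mapsto\CP_k^{\otimes(k+1)}$ maps quasi-isomorphically to the Hochschild complex of $\CQ$.

This diagonal is $\CR_{\bullet}$. Indeed, number the tensor factors $\CP_k$ by $0\leq i\leq k$. Let $Q_{a,b}(i)$ be the element $Q_{a,b}$ of the $i$th factor, and let $C_{a,b}(i,j)$ be the element $C_{a,b}$ in the $j$th copy of $S'$ in that factor. The faces and degeneracies are then those of section~\ref{sec:cells}. Finally, a quasi-isomorphism of nonnegatively graded complexes of free abelian groups is a homotopy equivalence.
\end{proof}

For computations we use a smaller complex. Let $R$ be the quotient of $\ZZ[x_1,\dots,x_d]$ by a regular sequence $f_1,\dots,f_c$, and suppose that $R$ is flat over $\ZZ$. By~\cite{GG}, $\HH_*(R)$ is the homology of
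$$\CT(R)=R\otimes\Lambda[dx_1,\dots,dx_d]\otimes\Gamma[\gamma_1,\dots,\gamma_c].$$
Here the $dx_i$ are exterior variables of degree one, the $\gamma_j$ are divided power variables of degree two, and the differential is the derivation that kills $R$ and the $dx_i$ and takes $\gamma_j^{[k]}$ to $df_j\,\gamma_j^{[k-1]}$.

\begin{prop} \label{prop:small}
For $1\leq m\leq9$, the group $\HH_k(\CQ)_m$ is free for all $k$ and is zero for $k\geq5$. The sum of the ranks over even $k$, and the sum over odd $k$, are both equal to $\kappa_m$.
\end{prop}
\begin{proof}
Only the generators and relations of weight at most nine play a role. Write $x=Q_{1,1}$ and $y=Q_{2,1}$. The relations $f_{a,1}$, for $a\leq4$, eliminate the variables $Q_{a,2}$, and the relations $f_{1,3}$ and $f_{1,4}$ eliminate $Q_{2,3}$ and $Q_{2,4}$. Replace the variable $Q_{1,3}$ by the element $w$ of section~\ref{sec:Q}. Since $Q_{1,2}+Q_{2,1}=x^2$, the relation $f_{1,2}-f_{2,1}$ becomes $-xw$. The only other relation is $f=f_{2,2}$. In this range of weights we may thus replace $\CQ$ by $R/(f)$, where
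$$R=R_0[Q_{2,1},\dots,Q_{9,1},\,Q_{1,4},\dots,Q_{1,9},\,Q_{3,3}],\qquad R_0=\ZZ[x,w]/(xw).$$
The variable $Q_{1,4}$ enters $f$ only through $Q_{2,3}=Q_{1,3}^2-Q_{1,4}Q_{1,2}$. So $f$ has degree one in $Q_{1,4}$, with leading coefficient $y(x^2-y)$. In particular $f$ is not a zero divisor in $R$, nor in $R/\ell R$ for any prime $\ell$, and $R/(f)$ is flat over $\ZZ$.

Consider first $\CT(R_0)$, bigraded by the degrees $(i,j)$ in $x$ and $w$. Its differential takes $\gamma$ to $x\,dw+w\,dx$. If exactly one of $i,j$ is zero, the homology is $\ZZ$ in degrees $0$ and $1$. If $i,j\geq1$, the complex has rank four. For $i>j$ it is acyclic, because
$$x^{i-j}\gamma^{[j]}\mapsto x^{i-j+1}dw\,\gamma^{[j-1]},\qquad x^{i-j-1}dx\,\gamma^{[j]}\mapsto\pm x^{i-j}dx\,dw\,\gamma^{[j-1]},$$
and the case $i<j$ is symmetric. For $i=j$, the only nonzero differential is $\gamma^{[i]}\mapsto(x\,dw+w\,dx)\gamma^{[i-1]}$, and the homology is $\ZZ$ in degrees $2i-1$ and $2i$.

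The homology of $\CT(R)$ is the tensor product of this with the differential forms in the remaining variables, so it is free. The least weights of classes of degree $1,2,3,4,5$ for $R_0$ are $1,4,8,8,12$, and the remaining variables have weights $2,3,4,4,5,\dots$. A class of degree at least five therefore has weight at least ten.

In weights at most nine, $\CT(R/(f))$ is quasi-isomorphic to the cone of the map
$$\CT(R)\oplus\CT(R)[1]\to\CT(R),\qquad(\omega,\eta)\mapsto f\omega+df\,\eta.$$
As $f$ has weight eight, $\omega$ and $\eta$ lie in the span of $1$, $x$ and $dx$. Compose this map with the chain map from $\CT(R)$ to the differential forms of the polynomial ring $R/(w)$, taken with zero differential. The composite is injective modulo every prime: the coefficient of $dQ_{1,4}$ determines $\eta$, and then $f\omega$ determines $\omega$. The map on homology is thus split injective, and the homology of the cone is its cokernel. This proves the first assertion.

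Put $g_a=(1+t^a)/(1-t^a)$. Modulo $t^{10}$, the generating function of the total ranks is
\begin{multline*}
\Big(1+\frac{2t}{1-t}+\frac{2t^3}{1-t^3}+\frac{2t^4}{1-t^4}\Big)(1-2t^8)\,g_2\,g_3\,(g_4g_5g_6g_7g_8)^2g_9^3\\
=1+2t+4t^2+10t^3+18t^4+34t^5+64t^6+110t^7+192t^8+320t^9.
\end{multline*}
In each factor, the classes of positive weight come in pairs of adjacent degrees. The even and odd ranks are therefore equal.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}} \label{sec:proof}

Part (1) is Proposition~\ref{prop:tensor}. Part (2) follows from Propositions~\ref{prop:d1}, \ref{prop:real} and~\ref{prop:HH}.

Let $m\leq9$. By Proposition~\ref{prop:small}, the $E_2$-page is free, and is concentrated in $0\leq k\leq4$ and even $q$. The only differential that could be nonzero is $d_3$. It is killed by $2$ and has free target, so it vanishes. The $E_{\infty}$-page is then free, so there are no extension problems, and (3) follows.

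For (4), let $\Sigma=\{(a_1,b_1),\dots,(a_k,b_k)\}$ be as in the statement. Let $Z_{\Sigma}$ be the $k$-cell of the monomial $\prod_iQ_{a_i,b_i}(i)$, and let
$$\pi_{\Sigma}:B\to C(T^k,M_N(\CC))$$
be the standard family $\prod_iu(\chi_i\rho,a_i,b_i)$. A representation in $Z_{\Sigma}$ has only Speh factors, with distinct supercuspidal labels and with $a,b\neq2$. By Lemma~\ref{lemma:rigid}, the only standard family in which it occurs is $\pi_{\Sigma}$, up to the order of the factors. The preimage of $Z_{\Sigma}$ in $T^k$ is open, so $Z_{\Sigma}$ is open in the spectrum of $B$ by Lemma~\ref{lemma:closure}. By Proposition~\ref{prop:layers}, the corresponding ideal is isomorphic to $C_0(\Delta^k_{\circ},M_N(\CC))$. Let $\beta_{\Sigma}\in K_k(B)$ be the image of its Bott generator.

The preimage of $Z_{\Sigma}$ in $T^k$ is a disjoint union of finitely many translates of one open simplex. Hence $\pi_{\Sigma}$ takes $\beta_{\Sigma}$ to a nonzero multiple of the top class of the torus. For $\Sigma'\neq\Sigma$, the map $\pi_{\Sigma'}$ kills the ideal, and so kills $\beta_{\Sigma}$. The classes $\beta_{\Sigma}$ are therefore linearly independent. Since some $b_i$ exceeds $1$, no representation in $Z_{\Sigma}$ is tempered, and $\beta_{\Sigma}$ maps to zero in the $K$-theory of the reduced algebra. \qed

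\section{The $L^{p+}$ completions} \label{sec:exotic}

Let $n\geq2$, and let $\pi$ be an irreducible unitary representation of $G_n$. Write $\pi$ as the Langlands quotient of $\nu^{x_1}\delta_1\times\dots\times\nu^{x_l}\delta_l$, with each $\delta_i$ a square integrable representation of some $G_{n_i}$. Listing each $x_i$ with multiplicity $n_i$ gives the {\em exponents} $e_1\geq\dots\geq e_n$ of $\pi$. Set
$$\theta(\pi)=\max_{1\leq i<n}\frac{2(e_1+\dots+e_i)}{i(n-i)}.$$
Let $2\leq p\leq\infty$. By Casselman's criterion (see~\cite{DGM}, section 6.2), the smooth matrix coefficients of $\pi$ are $L^{p+\varepsilon}$ modulo the center, for all $\varepsilon>0$, if and only if $\theta(\pi)\leq1-2/p$.

The exponents of $\pi$ are the union of those of its factors. The exponents of $u(\rho,a,b)$ are $\frac{b-1}2,\frac{b-3}2,\dots,\frac{1-b}2$, with equal multiplicities, and those of $c(\rho,a,b;s)$ are obtained from these by adding $\pm s$. Now $\theta$ is a continuous, symmetric and convex function of the exponents. As a function of the parameter $s$ of one complementary factor it is convex and even, and hence nondecreasing for $s\geq0$.

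Of the two constituents of $c(\rho,a,b;\frac12)$, the first has the exponents belonging to $s=\frac12$ and the second has those belonging to $s=0$. By Lemma~\ref{lemma:closure}, the condition $\theta\leq1-2/p$ is therefore closed. We let $C^*_{L^{p+}}(\PGL_n(F))$ be the quotient of $C^*(\PGL_n(F))$ whose spectrum is cut out by this condition (compare~\cite{dLS}, section 4). For $p=2$ it is the reduced algebra, and for $p=\infty$ it is the full algebra.

\begin{thm} \label{thm:exotic}
The quotient map
$$C^*_{L^{p+}}(\PGL_n(F))\to C^*_r(\PGL_n(F))$$
is an isomorphism on $K$-theory if and only if $(n-1)(1-2/p)<2$.
\end{thm}

In the rank one examples studied by Siebenand~\cite{Si}, the spectrum of the kernel is a half-open interval. We will cut the spectrum of the kernel into pieces that are fibered in such intervals.

\begin{proof}
Put $\theta_0=1-2/p$, and suppose first that $(n-1)\theta_0<2$. We show that the kernel has trivial $K$-theory, one block $\fs$ at a time. The part of the kernel in this block is Morita equivalent to the subquotient of $B_{\fs}$ with spectrum
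$$Y=\{\pi:\ \pi\text{ has trivial central character and }0<\theta(\pi)\leq\theta_0\}.$$
For $\pi\in Y$ we have $e_1\leq(n-1)\theta_0/2<1$. Each factor of $\pi$ is thus of one of three kinds:
\begin{enumerate}
\item[(0)] a square integrable representation $u(\rho,a,1)$;
\item[(1)] a representation $c(\rho,a,1;s)$ with $0<s<\frac12$, or a representation $u(\rho,a,2)$, to which we assign the parameter $s=\frac12$;
\item[(2)] a representation $c(\rho,a,2;s)$ with $0<s\leq s_0$, where $s_0=(n-1)\theta_0/2-\frac12<\frac12$.
\end{enumerate}
The {\em type} of $\pi$ records the number of factors of each kind, for each $a$ and each $\rho$ up to unramified twist. The {\em level} of $\pi$ is the pair $(j_2,j_1)$, where $j_i$ is the total number of factors of kind $i$. We order levels lexicographically. The tempered representations are those of level $(0,0)$. Taking the labels of the factors identifies the set $Y_{\tau}$ of elements of $Y$ of type $\tau$ with a closed subset of a space
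$$X_{\tau}=\prod_{\rho,a}\Sym^{l_0}(\RR/\ZZ)\times\Sym^{l_1}\big(\RR/\ZZ\times(0,\tfrac12]\big)\times\Sym^{l_2}\big(\RR/\ZZ\times(0,\tfrac12)\big),$$
where the $l_i$ depend on $\rho$ and $a$.

Consider a sequence in $Y_{\tau}$ that lies in one standard family and whose parameters converge there. We examine the constituents of the limiting member of the family. A factor of kind $2$ cannot reach $s=\frac12$. If such a factor reaches $s=0$, then every constituent has smaller $j_2$. If this does not happen, but a factor of kind $1$ reaches $s=0$, then every constituent has the same $j_2$ and smaller $j_1$. In the remaining case the sequence converges in $X_{\tau}$. Here we use the fact that $c(\rho,a,1;\frac12)$ is the sum of $u(\rho,a,2)$ and a tempered representation. It shows that the representation labeled by the limit in $X_{\tau}$ occurs exactly once, and that all other constituents have smaller level.

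By Lemma~\ref{lemma:closure}, it follows that the representations of level at most a given value form a closed subset of $Y$. It also follows that $Y_{\tau}$ is open and closed among the representations of its level, and that its topology is the one induced from $X_{\tau}$. Our algebra therefore has a finite composition series whose subquotients $D_{\tau}$ have the Hausdorff spectra $Y_{\tau}$. The trace of an element of $D_{\tau}$ is a continuous function on $Y_{\tau}$, because traces are continuous in standard families and constituents of smaller level contribute zero. Thus $D_{\tau}$ has continuous trace. The space $Y_{\tau}$ is locally compact and semialgebraic, so by the Atiyah-Hirzebruch spectral sequence for such algebras~\cite{Ro} it suffices to show that $H^*_c(Y_{\tau},\ZZ)=0$.

If $j_2>0$ we single out the factors of kind $2$. Otherwise $j_1>0$, and we single out those of kind $1$. Let $r$ be the largest of their parameters $s$. Dividing these parameters by $r$ identifies $X_{\tau}$ with $L\times(0,\frac12)$ in the first case and with $L\times(0,\frac12]$ in the second. Here $L$ is a locally compact Hausdorff space and $r$ is the second coordinate. The central character does not depend on $r$, and $\theta$ is continuous and nondecreasing in $r$. In the first case we also have $r\leq s_0$ on $Y_{\tau}$. So each fiber of $Y_{\tau}\to L$ is either empty or an interval $(0,r_0]$. Such an interval has no compactly supported cohomology, and the Leray spectral sequence gives $H^*_c(Y_{\tau},\ZZ)=0$.

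Now suppose that $(n-1)\theta_0\geq2$, so that $n\geq3$. We define a representation $\pi$ of $\PGL_n(F)$ as follows. If $n=3$, let $\pi$ be the trivial representation $u(1,1,3)$. If $n=4$, let $\pi=u(\chi,1,3)\times\chi^{-3}$, where $\chi$ is a unitary character with $\chi^4$ ramified. If $n\geq5$, let $\pi=u(1,1,3)\times\sigma$, where $\sigma$ is a supercuspidal representation of $\PGL_{n-3}(F)$. In each case the exponents are $1,0,\dots,0,-1$, so that $\theta(\pi)=2/(n-1)\leq\theta_0$.

Twisting the factors of $\pi$ by characters in $T$ gives a standard family. By Lemmas~\ref{lemma:closure} and~\ref{lemma:rigid}, its members form an open and closed subset of the unitary dual of $G_n$. Those with trivial central character form the spectrum of a direct summand of $C^*_{L^{p+}}(\PGL_n(F))$, and this summand maps to zero in the reduced algebra. The image of $e_U$ in the summand is a projection of nonzero finite rank in $\pi$. Its class is a nonzero element of the kernel on $K_0$.
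\end{proof}

\end{document}
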